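\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\vp}{\varphi}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dist}{\operatorname{dist}}

\title[Averaging on all polynomial time scales]{Averaging on all polynomial time scales for weakly nonlinear Schr\"odinger equations with typical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

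\begin{document}

\begin{abstract}
We study the weakly nonlinear Schr\"odinger equation
\[
u_t+i(-\Delta u+V(x)u)=-i\epsilon\,\partial_{\bar u}G(x,u)
\]
on a flat torus of any dimension, where $G$ is a real polynomial in $(u,\bar u)$. First-order averaging describes its solutions for times of order $\epsilon^{-1}$. We prove that for almost every smooth potential $V(x)$, every $r$ and all large $s$, solutions with data bounded in $H^s$ exist and stay bounded in $H^s$ for $|t|\le\epsilon^{-r}$, and that their actions are constant in the limit $\epsilon\to0$. In particular, small smooth solutions of Hamiltonian Schr\"odinger equations with a typical multiplicative potential exist almost globally. In dimensions $d\ge2$ this was known for convolution potentials.

The main step is a lower bound for small divisors formed by the eigenvalues of $-\Delta+V(x)$, with an exponent that does not depend on the smoothness of $V$.
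\end{abstract}

\maketitle

\section{Introduction}

\noindent{\it Equations.}
Let $T^d$, $d\ge1$, be the quotient of $\R^d$ by an arbitrary lattice, and let $\cZ\subset\R^d$ be the lattice of its frequencies. We write $u=\sum_{k\in\cZ}\hat u_ke^{ik\cdot x}$ and $\lan u,v\ran=\sum\hat u_k\overline{\hat v_k}$. The norms in $L^2$ and $H^s$ are denoted $\|\cdot\|$ and $\|\cdot\|_s$. We study the equation
\begin{equation}\label{eq}
u_t+i(-\Delta+V(x))u=-i\epsilon\,\partial_{\bar u}G(x,u;\epsilon),\qquad u(0)=u^0,\quad x\in T^d,
\end{equation}
where $V$ is real and $0<\epsilon\ll1$.

\medskip
\noindent{\bf Assumption A.} {\it The function $G$ is real and $C^\infty$-smooth on $T^d\times\C\times[0,1]$. For some integer $\varkappa$, each coefficient $G_j(x,u)$ of its Taylor series $\sum\epsilon^jG_j$ at $\epsilon=0$ is a polynomial in $(u,\bar u)$ of degree at most $\varkappa(j+1)$.}
\medskip

This covers all polynomial Hamiltonian nonlinearities, of either sign and with or without gauge invariance. After rescaling it also covers small solutions of equations with smooth nonlinearities.

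Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $A_V=-\Delta+V$, and let $\{\zeta_j\}$ be an orthonormal basis of real eigenfunctions. For $u=\sum v_j\zeta_j$ we define the actions $I_j(u)=\frac12|v_j|^2$ and the norms
\[
|u|_s^2=\sum(1+|\lambda_j|)^s|v_j|^2,\qquad |I|^\sim_s=\sum2(1+|\lambda_j|)^s|I_j| .
\]
If $V\in C^n$ and $0\le s\le n$, then $|\cdot|_s$ is equivalent to $\|\cdot\|_s$.

\medskip
\noindent{\it Effective equations.}
Huang, Kuksin and Maiocchi \cite{HKM} proved that, for any smooth potential, the actions of a solution are approximated on times of order $\epsilon^{-1}$ by those of an effective equation, obtained by resonant averaging of the nonlinearity. For typical potentials the eigenvalues are rationally independent \cite{Kuk}. Then the average of a Hamiltonian depends only on the actions, and the effective equation for \eqref{eq} keeps them constant; see also \cite{Hua}. It is pointed out in \cite{HKM} that this approach stops at the time scale $\epsilon^{-1}$. Normal forms may go further, but they need much more information on the spectrum. We supply this information for typical potentials in all dimensions.

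\medskip
\noindent{\it Potentials.}
Let $\psi$ be one of the functions
\[
\text{(a)}\quad\psi(t)=n\log(1+t),\qquad\qquad\text{(b)}\quad\psi(t)=\log^2(e+t)-1 ,
\]
and let $\cV$ be the space of real potentials $V=\sum V_me^{im\cdot x}$ such that
\[
\|V\|_\psi:=\sum_{m\in\cZ}e^{\psi(|m|)}|V_m|<\infty .
\]
In case (a) we have $C^{n+d+1}\subset\cV\subset C^n$. In case (b) the space $\cV$ consists of $C^\infty$-functions and contains all Gevrey functions. Consider the random potential
\begin{equation}\label{rand}
V=V^0+\sum_{m\in\cZ}\beta_m\xi_me^{im\cdot x},\qquad\beta_m=e^{-\psi(|m|)}(1+|m|)^{-2d-2},
\end{equation}
where the $\xi_m$ are standard complex Gaussian variables, independent except that $\xi_{-m}=\bar\xi_m$ (and $\xi_0$ is real). A property holds for {\it almost every} $V$ if, for each $V^0\in\cV$, it holds for \eqref{rand} with probability one. In case (a) such a property is prevalent in $C^{n+d+1}$ in the sense of \cite{HSY}. In case (b) it holds on a dense subset of $C^\infty$.

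\medskip
\noindent{\it Results.}
Our main result is proved in Section~\ref{s-av}.

\begin{theorem}\label{t-main}
For any $r\ge1$ and $\varkappa$ there is $s_*=s_*(d,r,\varkappa)$ with the following property. Let $s\ge s_*$ be an integer, and in case {\rm(a)} let $n\ge3s$. Then for almost every $V$ there is $C_*=C_*(V,s)$ such that for any $G$ satisfying Assumption~A, any $M>0$ and all sufficiently small $\epsilon$, every solution of \eqref{eq} with $\|u^0\|_s\le M$ exists for $|t|\le\epsilon^{-r}$ and satisfies
\[
\sup_{|t|\le\epsilon^{-r}}\|u(t)\|_s\le C_*M .
\]
Moreover, for any $s_1<s$,
\[
\sup_{|t|\le\epsilon^{-r}}|I(u(t))-I(u^0)|^\sim_{s_1}\to0\quad\text{as}\quad\epsilon\to0,
\]
uniformly in $u^0$.
\end{theorem}

In case (b) one set of potentials of full measure serves for all $r$, $\varkappa$ and $s$. Taking $G=\epsilon^{-3}F(x,\epsilon u)$ we obtain almost global existence of small solutions.

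\begin{corollary}\label{c-small}
In case {\rm(b)}, almost every $V$ has the following property. Let $F(x,u)=O(|u|^3)$ be a smooth real function, let $r\ge1$, and let $s\ge s_*(d,r,3)$ be an integer. If $\epsilon$ is small and $\|u(0)\|_s\le\epsilon$, then the solution of
\[
iu_t=-\Delta u+V(x)u+\partial_{\bar u}F(x,u)
\]
exists and satisfies $\|u(t)\|_s\le C_*\epsilon$ for $|t|\le\epsilon^{-r}$.
\end{corollary}

Some potentials have to be excluded. For the cubic equation on the square torus with $d=2$ and $V=0$, Sobolev norms may grow by any prescribed factor in a time of order $\epsilon^{-1}$ \cite{CKSTT}. Infinite cascades for that equation are constructed in \cite{Chen}.

Theorem~\ref{t-main} rests on a property of the spectrum, proved in Sections~\ref{s-loc}--\ref{s-sd}.

\begin{theorem}\label{t-div}
For any integers $q,K\ge1$ there are $\tau$ and $n_0$, depending only on $d,q,K$, with the following property. In case {\rm(a)} let $n\ge n_0$. Then for almost every $V$ and all sufficiently large integers $N$, if $\lambda_{j_1},\dots,\lambda_{j_q}\le N^2$, $\sigma_i=\pm1$ and
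\begin{equation}\label{near}
|\sigma_1\lambda_{j_1}+\dots+\sigma_q\lambda_{j_q}|\le N^{-\tau},
\end{equation}
then the terms of this sum split into pairs with opposite signs, in each of which the two eigenvalues differ by at most $N^{-K}$.
\end{theorem}

The pairs cannot be avoided, since for smooth $V$ most eigenvalues come in very close pairs, attached to the frequencies $\pm k$. The essential point is that $\tau$ {\it does not depend on $n$}. Indeed, a normal form with divisors $N^{-\tau}$ needs solutions with many more than $\tau$ derivatives, while a solution is in general hardly smoother than the potential. So a bound obtained by varying the coefficients $V_m$ with $|m|\sim N$, which have size $N^{-n}$, would be of no use.

\medskip
For $d=1$, long-time stability with typical potentials goes back to Bourgain \cite{B96} and Bambusi--Gr\'ebert \cite{BG}. For $d\ge2$ the known results replace $V(x)u$ by a convolution $V*u$, so that each eigenvalue has its own parameter \cite{BG,FG,BFM}; the same model is used in KAM theory \cite{EK}. Other works take their parameters from a mass \cite{BFG,BBGI}, or from the shape of the torus and the initial data \cite{BC}. To our knowledge, neither Corollary~\ref{c-small} nor Theorem~\ref{t-div} was known for multiplicative potentials in any dimension $d\ge2$. Asymptotic formulas for the eigenvalues are available \cite{FKT,BLM}, but their form depends on the resonances of the frequency $k$, and we do not use them.

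The idea of the proof of Theorem~\ref{t-div} is as follows. The gradient in $V$ of the sum \eqref{near} is the function $\sum\sigma_i\zeta_{j_i}^2$. We examine its Fourier coefficients at the frequencies $t\omega$, where $\omega\in\cZ$ is fixed and $t$ is far smaller than $N$. They are linear combinations of the coefficients of $V$, with weights which are analytic in $t$. If these combinations are all small, then the randomness of $V$ forces the weights to be small. The weights continue analytically to $t=\infty$, and their Laurent coefficients there determine the power sums $\sum\sigma_i\lambda_{j_i}^p$. So either the gradient is not too small, or the eigenvalues are paired.

The localisation in Section~\ref{s-loc} uses Bourgain's argument on the separation of resonant frequencies \cite{B99,BM}. The passage from Theorem~\ref{t-div} to Theorem~\ref{t-main} adapts known ideas. Low modes are treated by a Birkhoff normal form, as in \cite{BG,BFG}, and high modes by a reduction to Bourgain's clusters, as in \cite{B99,Del,BFM}.

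\medskip
\noindent{\it Generalizations.}
Theorem~\ref{t-div} does not involve the nonlinearity, so it is available for other perturbations of the linear equation. We do not treat here dissipative or stochastic perturbations, or Dirichlet boundary conditions. The proof uses that $\psi(t^2)\le C\psi(t)$, and it does not apply when the random part of \eqref{rand} is analytic.

\section{Localisation in the frequency space}\label{s-loc}

In Sections \ref{s-loc}--\ref{s-sd} we fix $q$, $K$, $V^0$ and a number $B\ge1$, and consider potentials with $\|V\|_\psi\le B$. We first prove that, almost surely and for large $N$, relation \eqref{near} implies
\begin{equation}\label{power}
\Big|\sum_i\sigma_i\lambda_{j_i}^p\Big|\le N^{-K},\qquad p=0,\dots,q .
\end{equation}
By $\alpha$ we denote a large number which depends only on $d,q,K$ and is chosen in Section~\ref{s-sd}. All statements hold when $N$ is large in terms of the fixed data. A constant $C$ {\it in an exponent of $N$} depends only on $d$ and $q$.

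The function $\psi$ is increasing and concave, and $\psi(0)=0$, so it is subadditive. As $t\to\infty$, we have $\psi(ct)/\psi(t)\to1$, while $\psi(t^c)/\psi(t)$ tends to $c$ in case (a) and to $c^2$ in case (b). By concavity, for large $\rho$,
\begin{equation}\label{gain}
\psi(t)+\psi(t')\ge\psi(t+t')+\tfrac12\psi(\rho)\qquad\text{if}\quad t,t'\ge\rho .
\end{equation}
If $\delta\ge0$ is a $1$-Lipschitz function on $\R^d$ and $w$ is the Fourier multiplier $e^{\psi(\delta(k))}$, then by subadditivity
\begin{equation}\label{wV}
\|wVu\|\le\|V\|_\psi\|wu\| .
\end{equation}

Define $\rho_0$ by $\psi(\rho_0)=\alpha\log N$, and for $0\le j\le q(d+1)$ set
\[
L_j=\rho_j^{d+5},\qquad R_j=L_j^{20},\qquad\rho_{j+1}=R_j^{2d+4}.
\]
We call the triples $(\rho,L,R)=(\rho_j,L_j,R_j)$ {\it scales} and write $\theta=e^{-\psi(L)}$. There is $C_0=C_0(d,q)$ such that $\alpha\log N\le\psi(\rho)\le\psi(R)\le C_0\alpha\log N$ for each scale. We take $n_0\ge10(d+1)C_0\alpha$, and also so large that $V$ has the bounded number of derivatives used in Section~\ref{s-den}. Then in both cases $\log^2N\le\rho\le R\le N^{1/(10d+10)}$, and for any fixed $c>0$,
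\begin{equation}\label{theta}
\begin{gathered}
N^{-C_0\alpha}\le\theta\le N^{-\alpha},\qquad e^{-\psi(cL)}=\theta N^{o(1)},\qquad e^{-\psi(R/3)}\le\theta^{12},\\
\beta_m\ge\theta/N\quad\text{for}\quad|m|\le cL .
\end{gathered}
\end{equation}

For $k\in\cZ$ let $S(k)=\{k'\in\cZ:\ ||k'|^2-|k|^2|\le10B\}$. A scale is {\it adapted} to $k$ if $S(k)$ has no points with $\rho<|k'-k|\le R$, and if either $|k|\le\rho$ or $|k|\ge R$.

\begin{lemma}\label{l-scale}
For any $k_1,\dots,k_q\in\cZ$ some scale is adapted to all of them.
\end{lemma}

\begin{proof}
The volume of a parallelepiped spanned by independent vectors of $\cZ$ is bounded from below. So if such vectors $l_i$ span a space $\mathcal L$, and $\pi_{\mathcal L}$ is the orthogonal projection to it, then by Cramer's rule
\begin{equation}\label{cramer}
|l_i|\le t,\quad k\cdot l_i=O(t^2)\ \text{ for all } i\qquad\Longrightarrow\qquad|\pi_{\mathcal L}k|=O(t^{d+1}).
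\end{equation}
Fix $k$, and let $\mathcal L(t)$ be the span of the vectors $l$ with $k+l\in S(k)$ and $|l|\le t$. Such vectors satisfy $k\cdot l=O(t^2)$. Suppose that $\mathcal L(t)=\mathcal L(R)$ for $t=\rho^{1/(d+2)}$. If $k+l\in S(k)$ and $|l|\le R$, then $|l|^2\le10B+O(t^{d+1})|l|$ by \eqref{cramer}, so $|l|\le\rho$.

The intervals $[\rho_j^{1/(d+2)},R_j]$ are disjoint. The dimension of $\mathcal L(t)$ changes on at most $d$ of them, and $|k|$ belongs to at most one. So at most $d+1$ scales are not adapted to $k$, while there are $q(d+1)+1$ scales.
\end{proof}

For a given scale let $A_V^k$ be the compression of $A_V$ to the finite-dimensional space of functions with frequencies $|k'-k|\le R$.

\begin{lemma}\label{l-block}
For each eigenvalue $\lambda\le N^2$ of $A_V$ there is $k\in\cZ$ with $||k|^2-\lambda|\le2B$ such that, for any scale adapted to $k$, the operator $A^k_V$ has an eigenvalue within distance $\theta^{10}$ of $\lambda$.
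\end{lemma}

\begin{proof}
Let $\zeta$ be a normalised eigenfunction and $\Sigma=\{k':||k'|^2-\lambda|\le2B\}$. Since $\|(\Delta+\lambda)\zeta\|\le B$, at least $3/4$ of $\sum|\hat\zeta_{k'}|^2$ comes from $\Sigma$. So $|\hat\zeta_k|\ge N^{-d}$ for some $k\in\Sigma$. Note that $\Sigma\subset S(k)$.

Let $w$ be the multiplier $e^{\psi(\min(\dist(\cdot,\Sigma),t))}$. Outside $\Sigma$ we have $|\hat\zeta_{k'}|\le|\widehat{V\zeta}_{k'}|/2B$, so \eqref{wV} gives $\|w\zeta\|\le1+\frac12\|w\zeta\|$. Thus $\|w\zeta\|\le2$, and we may let $t\to\infty$.

Let $\Pi$ be the projection to the frequencies $|k'-k|\le R/2$. The sphere $|k'-k|=R/2$ is at distance at least $R/3$ from $\Sigma$. So $\dist(k',\Sigma)+|k'-k''|\ge R/3$ whenever $k'$ and $k''$ lie on different sides of it. Hence
\[
\|(A_V-\lambda)\Pi\zeta\|=\|[V,\Pi]\zeta\|\le2Be^{-\psi(R/3)}\le2B\theta^{12}.
\]
Since $\|\Pi\zeta\|\ge N^{-d}$, the assertion follows if $\alpha\ge d$.
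\end{proof}

Now let a scale be adapted to $k$, where $|k|\le2N$, and let $|\lambda-|k|^2|\le3B$. From now on $w$ is the multiplier $e^{\psi((|k'-k|-\rho)_+)}$. By $\cQ(V,k,\lambda)$ we denote the set of {\it quasimodes}, that is, of functions $\vp$ with frequencies $|k'-k|\le R$ such that
\[
\|\vp\|=1,\qquad\|w\vp\|\le2,\qquad\|(A_V-\lambda)\vp\|\le\theta^2 .
\]

\begin{lemma}\label{l-quasi}
Let $\|V'-V\|_\psi\le\theta^3$ and $|\lambda'-\lambda|\le\theta^3$. Then any normalised eigenvector $\vp$ of $A^k_{V'}$ with the eigenvalue $\lambda'$ belongs to $\cQ(V,k,\lambda)$.
\end{lemma}

\begin{proof}
We have $\|V'\|_\psi\le2B$, and $||k'|^2-\lambda'|\ge6B$ for $\rho<|k'-k|\le R$. As above, $\|w\vp\|\le1+\frac13\|w\vp\|$. The function $(A_{V'}-\lambda')\vp$ is the part of $V'\vp$ with frequencies $|k'-k|>R$, so its norm is at most $4Be^{-\psi(R-\rho)}\le\theta^3$.
\end{proof}

\section{Densities of quasimodes}\label{s-den}

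We first choose the directions in which densities will be examined. A set $\Omega'\subset\cZ\setminus\{0\}$ is {\it complete} if, for each $p\le2q$, the functions $(\omega\cdot\eta)^p$, $\omega\in\Omega'$, span the homogeneous polynomials of degree $p$ in $\eta\in\R^d$.

\begin{lemma}\label{l-dir}
There are a finite set $\Omega\subset\cZ\setminus\{0\}$ and $c_*>0$ such that for any $k_1,\dots,k_q$ the set of $\omega\in\Omega$ satisfying $|\omega\cdot k_i|\ge c_*|k_i|$ for all $i$ is complete.
\end{lemma}

\begin{proof}
We may assume that the $k_i$ are unit vectors of $\R^d$. No non-zero polynomial vanishes on the set $\{\omega\in\cZ:\prod_i\omega\cdot k_i\ne0\}$, since none vanishes on $\cZ$. So this set is complete and has a finite complete subset. The latter also serves for nearby vectors $k_i$, and the assertion follows by compactness.
\end{proof}

In the rest of this section we fix $\vp\in\cQ(V,k,\lambda)$ and $\omega\in\Omega$ with $|\omega\cdot k|\ge c_*|k|$. We write $A=A_V$, $D=-i\nabla$, and denote by $E_l$ the multiplication by $e^{il\cdot x}$. Let $P$ be the projection to the frequencies in $\Lambda=\{|k'-k|\le2\rho\}$. For $z\in\C$ put
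\[
A(z)=A+2z\,\omega\cdot D+z^2|\omega|^2,\qquad c=2\,\omega\cdot k/|\omega|^2 .
\]
For an integer $t$ we have $A(t)=E_{-t\omega}AE_{t\omega}$.

For $k'\in\Lambda$ the symbol of $A(z)-V-\lambda$ equals
\[
|\omega|^2z(z+c)+O(\rho|z|+\rho|k|+\rho^2).
\]
Here $|k|=O(|c|)$, and $|c|\le|z|+|z+c|$. So the modulus of the symbol exceeds $2B+1$ when $|z|,|z+c|\ge\rho^2/2$. For such $z$ the operator $P(A(z)-\lambda)P$ has an inverse $\Gamma(z)=P\Gamma(z)P$, given by a Neumann series, and by \eqref{wV}
\[
\|\Gamma(z)\|\le1,\qquad\|w\Gamma(z)w^{-1}\|\le1 .
\]
It is self-adjoint for real $z$. Define
\begin{equation}\label{f}
f_l(z)=\lan\Gamma(z)E_lP\vp,\vp\ran+\lan E_l\Gamma(-z)\vp,P\vp\ran,\qquad l\in\cZ .
\end{equation}
These functions vanish for $|l|>4\rho$. They are holomorphic and bounded by $2$ outside the discs of radius $\rho^2/2$ with centres $0$ and $\pm c$, and they vanish at infinity. Since the scale is adapted to $k$,
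\begin{equation}\label{holes}
\text{either}\quad|c|=O(\rho),\qquad\text{or}\quad L^2\le|c|=O(N).
\end{equation}

Let $\cD_\vp(m)=\lan E_{-m}\vp,\vp\ran$ be the Fourier coefficients of the density $|\vp|^2$.

\begin{lemma}\label{l-den}
For any integer $t\in[L,2L]$,
\[
\Big|\cD_\vp(t\omega)+\sum_lV_{t\omega+l}f_l(t)\Big|\le\theta N^{-\alpha/3}.
\]
\end{lemma}

\begin{proof}
Let $m=t\omega$. Write $1=P+P'+P''$, where $P'$ projects to $\Lambda-m$, which is disjoint from $\Lambda$. If a frequency $k'$ lies in neither set, then the numbers $|k'-k|-\rho$ and $|k'+m-k|-\rho$ are at least $\rho$, and their sum is at least $|m|-2\rho$. So by \eqref{gain} and \eqref{theta}, for any function $g$,
\begin{equation}\label{rest}
|\lan P''E_{-m}\vp,g\ran|\le2\|wg\|\,e^{-\psi(|m|-2\rho)-\psi(\rho)/2}\le\|wg\|\,\theta N^{-\alpha/2+o(1)}.
\end{equation}
With $g=\vp$ this bounds the contribution of $P''$ to $\cD_\vp(m)$.

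Next, $\|(A(t)-\lambda)E_{-m}\vp\|\le\theta^2$. Applying $\Gamma(t)$ and using $P'E_{-m}=E_{-m}P$, we get
\[
PE_{-m}\vp=-\Gamma(t)VE_{-m}P\vp-\Gamma(t)VP''E_{-m}\vp+O(\theta^2).
\]
We take the scalar product with $\vp$. To the second term we apply \eqref{rest} with $g=V\Gamma(t)\vp$, for which $\|wg\|\le2B$. Since $VE_{-m}=\sum_lV_{m+l}E_l$, this gives
\begin{equation}\label{first}
\lan PE_{-m}\vp,\vp\ran=-\sum_lV_{m+l}\lan\Gamma(t)E_lP\vp,\vp\ran+O(\theta N^{-\alpha/2+o(1)}).
\end{equation}
Finally, $\lan P'E_{-m}\vp,\vp\ran=\overline{\lan PE_m\vp,\vp\ran}$. Formula \eqref{first} also holds with $-t$ in place of $t$. Its complex conjugate, after the change $l\mapsto-l$, produces the second term in \eqref{f}.
\end{proof}

To expand $f_l$ at infinity we define differential operators $Q_p=Q_{p,\omega}$ by
\[
Q_{-1}=0,\qquad Q_0=|\omega|^{-2},\qquad|\omega|^2Q_p=-2(\omega\cdot D)Q_{p-1}-[A,Q_{p-2}].
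\]
They do not depend on $k$, $\lambda$ or $\vp$. By induction, $Q_p$ has order $p$ and principal part $|\omega|^{-2p-2}(-2\omega\cdot D)^p$, and its coefficients are polynomials in the derivatives of $V$. Complex conjugation multiplies $Q_p$ by $(-1)^p$. So for even $p$ its adjoint equals its transpose $Q_p^\top$.

\begin{lemma}\label{l-laur}
For even $p\le2q$ and all $l\in\cZ$, the coefficient of $z^{-p-2}$ in the expansion of $f_l$ at infinity equals
\[
\lan(Q_p^\top E_l+E_lQ_p)\vp,\vp\ran+O(N^{C-\alpha/2}),
\]
uniformly in $l$.
\end{lemma}

\begin{proof}
We have $\Gamma(z)=\sum_{p\ge0}z^{-p-2}\Gamma_p$, where the $\Gamma_p$ are self-adjoint and
\[
\Gamma_{-1}=0,\qquad\Gamma_0=|\omega|^{-2}P,\qquad|\omega|^2\Gamma_p=-2(\omega\cdot D)\Gamma_{p-1}-P(A-\lambda)\Gamma_{p-2}.
\]
All frequencies of $\vp$ are at most $3N$. So, for $p\le2q$, we have $\|w^{1/2}Q_p\vp\|\le N^C$. Since $w\ge N^\alpha$ outside $\Lambda$, it follows that $\|(1-P)Q_p\vp\|\le N^{C-\alpha/2}$. Also $\|Q_p(A-\lambda)\vp\|\le N^C\theta$, by interpolation between $L^2$ and $H^{2p}$.

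The differences $\delta_p=\Gamma_p\vp-PQ_p\vp$ satisfy $\delta_{-1}=\delta_0=0$ and
\[
|\omega|^2\delta_p=-2(\omega\cdot D)\delta_{p-1}-P(A-\lambda)\delta_{p-2}+PV(1-P)Q_{p-2}\vp-PQ_{p-2}(A-\lambda)\vp .
\]
By induction, $\|\Gamma_p\vp-Q_p\vp\|\le N^{C-\alpha/2}$. For even $p$ the coefficient in question is $\lan E_lP\vp,\Gamma_p\vp\ran+\lan E_l\Gamma_p\vp,P\vp\ran$. It remains to replace $\Gamma_p\vp$ by $Q_p\vp$ and $P\vp$ by $\vp$.
\end{proof}

The next identity shows that these coefficients determine the powers of $\lambda$.

\begin{lemma}\label{l-alg}
Let $\Omega'\subset\Omega$ be complete and $0\le j\le q$. Then
\[
A^j=\sum_{\omega\in\Omega'}\ \sum_{p=0,2,\dots,2j}\big(Q_{p,\omega}^\top a_{p,\omega}+a_{p,\omega}Q_{p,\omega}\big),
\]
where the functions $a_{p,\omega}(x)$ are polynomials in the derivatives of $V$ up to an order depending only on $q$.
\end{lemma}

\begin{proof}
Let $S$ be a differential operator of order $p\le2q$ with $S^\top=S$. Transposition multiplies the principal symbol by $(-1)^p$, so $p$ is even. By completeness the principal symbol of $S$ equals that of $\sum_\omega(Q_{p,\omega}^\top a_\omega+a_\omega Q_{p,\omega})$, where the $a_\omega$ are linear combinations of the leading coefficients of $S$. The difference of the two operators has lower order and again equals its transpose. We apply this repeatedly, starting from $S=A^j$.
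\end{proof}

\section{Two lemmas on analytic functions}\label{s-an}

Fix a scale, and let $\cT$ be the set of multiples of $\lceil\rho^2\rceil$ in $[L,2L]$. Then $\#\cT\ge\frac12\rho^{d+3}$.

\begin{lemma}\label{l-rand}
Let $\alpha\ge24$. There are an absolute constant $\gamma>0$ and an event $\cE$ of probability at least $1-N^{-3}$ with the following property. Let $V\in\cE$, $\|V\|_\psi\le B$ and $\omega\in\Omega$. Let $g_l$, $|l|\le4\rho$, be any functions, holomorphic and bounded by $2q$ in the annulus $L/4<|z|<4L$, such that
\begin{equation}\label{small}
\Big|\sum_lV_{t\omega+l}\,g_l(t)\Big|\le\theta N^{-\alpha/4}\qquad\text{for all}\quad t\in\cT .
\end{equation}
Then $|g_l(z)|\le N^{-\gamma\alpha}$ for $|z|=L$ and all $l$.
\end{lemma}

\begin{proof}
Truncate the Taylor series at $z=3L/2$ after $O(\log N)$ terms and round its coefficients. We obtain a deterministic set of $\exp O(\rho^d\log^2N)$ families $g'=(g'_l)$ such that any family $(g_l)$ as above is within $N^{-\alpha}$ of one of them, uniformly on $[L,2L]$. Call $g'$ {\it large} if $\max_l|g'_l(t)|\ge N^{-\alpha/8}$ for at least half of the points $t\in\cT$.

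For fixed $\omega$ the balls $\{t\omega+l:|l|\le4\rho\}$, $t\in\cT$, are disjoint and lie in the half-space $\omega\cdot m>0$. So the sums $X_t=\sum_lV_{t\omega+l}g'_l(t)$ are independent complex Gaussian variables. By \eqref{theta} their standard deviations are at least $\theta N^{-1}\max_l|g_l'(t)|$. Hence for a large $g'$, whatever the means of the $X_t$ are,
\[
\mathbf P\big\{\max_t|X_t|\le2\theta N^{-\alpha/4}\big\}\le2^{-\#\cT}.
\]
Let $\cE$ be the event that this happens for no large $g'$ and no $\omega\in\Omega$. Since $\rho\ge\log^2N$, its probability is at least $1-N^{-3}$.

Now assume \eqref{small}, and let $g'$ approximate $(g_l)$. Since $\sum_{|l|\le4\rho}|V_{t\omega+l}|\le\theta N^{o(1)}$, we get $\max|X_t|\le2\theta N^{-\alpha/4}$. So $g'$ is not large, and all $|g_l|$ are at most $2N^{-\alpha/8}$ on at least half of $\cT$.

Some interval of length $L/100$ contains at least $\#\cT/200$ of these points. For any $J=O(\log N)$ we can choose $J$ of them with mutual distances at least $c_1L/J$, where $c_1>0$ is absolute. Consider the disc of radius $L/100$ about the centre of this interval. There the Lagrange basis polynomials for the chosen nodes are bounded by $C_1^J$, with an absolute $C_1$. The interpolation error is $O(2^{-J})$, by Hermite's formula on the concentric circle of radius $L/2$. Taking $J$ to be a small absolute multiple of $\alpha\log N$, we get $|g_l|\le N^{-\gamma_1\alpha}$ in the disc, with an absolute $\gamma_1>0$. A bounded number of applications of the three circles theorem carries this bound to $|z|=L$, with a smaller absolute exponent.
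\end{proof}

\begin{lemma}\label{l-out}
For each $K_1$ there is $K_2=K_2(q,K_1)$ with the following property. Let $c_j$ be at most $2q$ points with $L^2\le|c_j|=O(N)$. Let $g$ be holomorphic and bounded by $2q$ on
\[
\mathcal O=\{|z|\ge L\}\setminus\textstyle\bigcup_j\{|z-c_j|<\rho^2\}.
\]
If $|g|\le N^{-K_2}$ for $|z|=L$, then $|g|\le N^{-K_1}$ for $|z|=N^2$.
\end{lemma}

\begin{proof}
Order the points so that $|c_1|\ge|c_2|\ge\dots$, and define
\[
\kappa_j=2\Big(K_1+2+\sum_{i<j}(\kappa_i+2)\Big),\qquad J_j=\Big\lceil\frac{\kappa_j\log N}{\log|c_j|}\Big\rceil .
\]
Then $N^{\kappa_j}\le|c_j|^{J_j}\le N^{\kappa_j+2}$ and $J_j=o(\log N)$. Consider the function
\[
\tilde g(z)=g(z)\prod_j(1-c_j/z)^{J_j}.
\]
On the circle $|z-c_j|=\rho^2$ the modulus of $1-c_i/z$ is at most $|c_j|^{-1/2}$ for $i=j$, at most $|c_i|$ for $i<j$, and at most $3$ for $i>j$. So on the part of $\partial\mathcal O$ which lies on this circle,
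\[
|\tilde g|\le N^{1-\kappa_j/2+\sum_{i<j}(\kappa_i+2)}=N^{-K_1-1}.
\]
On $|z|=L$ we have $|\tilde g|\le N^{-K_2+\sum_j(\kappa_j+2)}$, which is also at most $N^{-K_1-1}$ for a suitable $K_2$. The function $\tilde g$ is bounded at infinity, so by the maximum principle this bound holds in $\mathcal O$. For $|z|=N^2$ the product equals $1+o(1)$.
\end{proof}

\section{Proof of Theorem \ref{t-div}}\label{s-sd}

Fix signs $\sigma_i$, points $k_1,\dots,k_q$ with $|k_i|\le2N$, and a scale adapted to all of them. Let $\mathcal M=\{t\omega:t\in\cT,\ \omega\in\Omega\}$.

\begin{proposition}\label{p-grad}
Let $\alpha$ be large in terms of $d,q,K$. Let $V\in\cE$, $\|V\|_\psi\le B$ and $|\mu_i-|k_i|^2|\le3B$. Suppose that a convex combination $\cD$ of functions $\sum_i\sigma_i\cD_{\vp_i}$, where $\vp_i\in\cQ(V,k_i,\mu_i)$, satisfies $|\cD(m)|\le\theta N^{-\alpha/3}$ for all $m\in\mathcal M$. Then
\[
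\Big|\sum_i\sigma_i\mu_i^j\Big|\le N^{-K-1},\qquad j=0,\dots,q .
\]
\end{proposition}

\begin{proof}
For an operator $S$ let $\ell(S)$ be the same convex combination of the numbers $\sum_i\sigma_i\lan S\vp_i,\vp_i\ran$. Let $\Omega'$ be the complete set which Lemma~\ref{l-dir} gives for $k_1,\dots,k_q$. For $\omega\in\Omega'$ let $g_l$ be the corresponding combination of the functions \eqref{f}. It is bounded by $2q$.

By Lemma~\ref{l-den} the functions $g_l$ satisfy \eqref{small}. In view of \eqref{holes}, Lemmas \ref{l-rand} and \ref{l-out} apply to them. Take $K_1=K+4q+7$ and $\alpha\ge K_2/\gamma$. Then $|g_l|\le N^{-K_1}$ for $|z|=N^2$. So for $p\le2q$ the coefficient of $z^{-p-2}$ in $g_l$ is at most $N^{-K-3}$. By Lemma~\ref{l-laur}, for large $\alpha$,
\[
|\ell(Q_{p,\omega}^\top E_l+E_lQ_{p,\omega})|\le2N^{-K-3}
\]
for all even $p\le2q$, $\omega\in\Omega'$ and $l\in\cZ$. The functions $a_{p,\omega}$ in Lemma~\ref{l-alg} have absolutely convergent Fourier series, with sums bounded independently of $N$. Hence $\ell(A^j)=O(N^{-K-3})$. Finally, $\lan A^j\vp_i,\vp_i\ran=\mu_i^j+O(N^C\theta^2)$.
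\end{proof}

We now fix $\alpha$ as in the proposition, requiring also that $\alpha\ge q(d+2)+24$. For each $i$ fix an index, and let $\mu_i(V)$ be the eigenvalue of $A_V^{k_i}$ with this index, in increasing order. Put $F(V)=\sum\sigma_i\mu_i(V)$. Let $\mathcal B$ be the set of $V\in\cE$ such that $\|V\|_\psi\le B$, $|\mu_i(V)-|k_i|^2|\le3B$ for all $i$, and
\[
|F(V)|\le\theta^9,\qquad\max_{0\le j\le q}\Big|\sum_i\sigma_i\mu_i(V)^j\Big|>N^{-K-1}.
\]

\begin{lemma}\label{l-prob}
The probability of $\mathcal B$ is at most $\theta$.
\end{lemma}

\begin{proof}
Condition on all $\xi_m$ with $\pm m\notin\mathcal M$. The real and imaginary parts of the remaining independent variables form a Gaussian vector $X\in\R^\nu$, where $\nu\le N$. Divide $\R^\nu$ into cubes of side $\theta^4$. Consider a cube which contains a point $V\in\mathcal B$. All its points $V'$ satisfy $\|V'-V\|_\psi\le\theta^3$. So, by Lemma~\ref{l-quasi}, each normalised eigenvector of $A_{V'}^{k_i}$ with the eigenvalue $\mu_i(V')$ belongs to $\cQ_i:=\cQ(V,k_i,\mu_i(V))$.

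Consider the vectors
\[
Y=\sum_i\sigma_i\lan(\nabla_XV)\vp_i,\vp_i\ran\in\R^\nu,\qquad\vp_i\in\cQ_i .
\]
Their components are the real and imaginary parts of $2\beta_m\sum\sigma_i\cD_{\vp_i}(m)$, $m\in\mathcal M$. By Proposition~\ref{p-grad} and \eqref{theta}, the convex hull of these vectors is at distance at least $\theta^2N^{-1-\alpha/3}\ge\theta^3$ from the origin. So there is a unit vector $h$ such that $h\cdot Y\ge\theta^3$ for all of them.

On a line parallel to $h$ the function $F$ is continuous and piecewise analytic, by Rellich's theorem \cite{Kato}. Inside the cube its derivative has the form $h\cdot Y$. So the set $\{|F|\le\theta^9\}$ meets each such line in the cube in a set of length at most $2\theta^6$. It therefore occupies at most the fraction $2\sqrt\nu\,\theta^2$ of the volume of the cube.

Since $\|V\|_\psi\le B$, the coordinates of $X$ in the cube are at most $N$. So the Gaussian density varies there by a factor at most $2$. Summing over the cubes we get the bound $4\sqrt N\theta^2\le\theta$.
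\end{proof}

There are at most $N^{q(d+2)}$ choices of the signs, the points $k_i$, the scale and the indices. So with probability $1-O(N^{-2})$ the potential lies in the event $\cE$ of every scale and in none of the sets $\mathcal B$. By the Borel--Cantelli lemma this holds almost surely for all large $N$.

Let $\tau=10C_0\alpha$, so that $N^{-\tau}\le\theta^{10}$ for each scale. Assume \eqref{near} and $\|V\|_\psi\le B$. By Lemmas \ref{l-block} and \ref{l-scale} there are points $k_i$, a common adapted scale and eigenvalues $\mu_i(V)$ such that $|\mu_i(V)-\lambda_{j_i}|\le\theta^{10}$. Then $|F(V)|\le\theta^9$. Since $V\notin\mathcal B$, all power sums $\sum\sigma_i\mu_i(V)^j$, $j\le q$, are at most $N^{-K-1}$ in modulus, and \eqref{power} follows. As $B$ is arbitrary and $\tau$ does not depend on it, this holds for almost every $V$.

It remains to apply \eqref{power} with a larger exponent $K'$ in place of $K$. The case $p=0$ shows that there are equally many signs of each kind. By Newton's identities, the polynomials $\mathcal P_\pm(z)=\prod_{\sigma_i=\pm1}(z-\lambda_{j_i})$ differ by at most $N^{C-K'}$ for $|z|\le2N^2$. Take the union of the discs of radius $N^{-K-1}$ about all the $\lambda_{j_i}$. On its boundary $|\mathcal P_+|\ge N^{-q(K+1)}$. If $K'>C+q(K+1)$, then by Rouch\'e's theorem each component of the union contains equally many zeros of $\mathcal P_+$ and $\mathcal P_-$. The components have diameter less than $N^{-K}$. This proves Theorem~\ref{t-div}. \qed

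\section{Proof of the averaging theorem}\label{s-av}

Let $C_d\ge1$ be the constant from Lemma~\ref{l-chain}. Set
\[
c=\frac1{15(C_d+1)},\qquad\ell=\Big\lceil\frac{2(r+1)}c\Big\rceil,\qquad N=\epsilon^{-\ell/s}.
\]
We use Theorem~\ref{t-div} with $K=d+2$ and all $q\le\varkappa\ell$, and denote by $\tau$ and $n_0$ the largest of the corresponding numbers. We take $s_*\ge\max(12d,n_0)$; one more restriction appears in Lemma~\ref{l-low}. Let $V$ satisfy the conclusion of Theorem~\ref{t-div} and have simple spectrum (Lemma~\ref{l-simple}).

Equation \eqref{eq} is locally well posed in $H^s$. We consider $t\ge0$; negative times are treated in the same way. Assume that
\begin{equation}\label{boot}
\|u(t)\|_s\le M_1\qquad\text{for}\quad0\le t\le T,\qquad\text{where}\quad T\le\epsilon^{-r}.
\end{equation}
We will show that then $\|u(t)\|_s\le C_*M$ on $[0,T]$ for small $\epsilon$, with $C_*=C_*(V,s)\ge1$. Taking $M_1=2C_*M$, we obtain the first assertion of the theorem by continuity. Below, constants $C$ and quantities $o(1)$ may depend on $M_1$, but not on $T$ or $u^0$.

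Cut the spectrum of $A_V$ at all gaps longer than $N^{-d-2}$, and call the pieces {\it packets}. There are $O(N^d)$ eigenvalues below $2N^2$, so the packets which meet $(-\infty,N^2]$ have diameter $O(N^{-2})$. Let $P_1$ and $P_2$ be the spectral projections to the unions of the packets which meet $(-\infty,N]$ and $(-\infty,N^2]$, respectively.

\begin{lemma}\label{l-low}
If $s$ is large in terms of $d,r,\varkappa$, then on $[0,T]$ we have $|P_1u(t)|_s\le|u^0|_s+o(1)$, and $I_j(u(t))=I_j(u^0)+o(1)$ for each fixed $j$.
\end{lemma}

\begin{proof}
Let $y=P_2u$. For a real function $H$ on the finite-dimensional space $P_2L^2$ write $X_H=-i\partial_{\bar y}H$. Put
\[
H=H_0+\sum_{j=1}^\ell\epsilon^jH_j,\qquad H_0=\lan A_Vy,y\ran,\qquad H_j=\lan G_{j-1}(x,y),1\ran .
\]
By \eqref{boot} we have $\|u-y\|\le CN^{-s}=C\epsilon^\ell$. Hence $\|y_t-X_H(y)\|\le C\epsilon^\ell$.

For a homogeneous polynomial $Q$ regard $X_Q$ as a symmetric multilinear map. Let $\cN(Q)$ be the larger of its operator norms with respect to $\|\cdot\|$ and to $|\cdot|_s$. For a general polynomial we sum over the homogeneous parts. Then $\cN(\{Q,Q'\})\le C\cN(Q)\cN(Q')$ for polynomials of bounded degree. Since $H^s$ is an algebra and $\|y\|_{L^\infty}\le CN^d\|y\|$, we have $\cN(H_j)\le CN^{d\varkappa\ell}$.

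Let $\deg Q\le\varkappa\ell$. Denote by $Z$ the average of $Q$ over the torus which rotates the modes of each packet by a common phase. Then $\cN(Z)\le\cN(Q)$. Along the linear flow $U_t=e^{-itA_V}$, each monomial in $v_j,\bar v_j$ is multiplied by $e^{-it\mu}$, where $\mu$ is a signed sum of eigenvalues. By Theorem~\ref{t-div}, applied with $\lceil2N\rceil$ in place of $N$, all monomials of $Q-Z$ have $|\mu|\ge N^{-\tau-1}$. Choose a real function $\phi$ such that
\[
\int\phi(t)e^{-it\mu}\,dt=\frac i\mu\quad\text{for}\quad|\mu|\ge N^{-\tau-1},\qquad\|\phi\|_{L^1}\le CN^{\tau+1}.
\]
Then $\chi=\int\phi(t)\,(Q-Z)\circ U_t\,dt$ solves the homological equation $\frac d{dt}\big|_{t=0}\chi\circ U_t=Q-Z$. Since $U_t$ preserves both norms, $\cN(\chi)\le CN^{\tau+1}\cN(Q)$.

We now construct the usual Lie transform $\Phi$, the time-one map of a Hamiltonian $\sum_{j\le\ell}\epsilon^j\chi_j$. At the order $\epsilon^j$ the homological equation is solved for a polynomial of degree at most $\varkappa j$. We obtain
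\[
H\circ\Phi=H_0+\sum_{j=1}^\ell\epsilon^jZ_j+\mathcal R,
\]
where the $Z_j$ are invariant under the rotations of packets. Here $\cN(\chi_j),\cN(Z_j)\le CN^{C_1}$, and $\|X_{\mathcal R}\|\le C\epsilon^{\ell+1}N^{C_1}$ on bounded sets of $L^2$. These bounds hold provided that $\epsilon N^{C_1}\ll1$, with an exponent $C_1=C_1(d,\varkappa,\ell,\tau)$ which does not depend on $s$. We require $s_*\ge2\ell C_1$, so that $\epsilon N^{C_1}\le\epsilon^{1/2}$. Then on bounded sets $\Phi^{\pm1}=\mathrm{id}+O(\epsilon^{1/2})$ in $C^1$, with respect to both norms.

The curve $\tilde y=\Phi^{-1}(y)$ satisfies $|\tilde y-y|_s\le C\epsilon^{1/2}$. It solves the equation with the Hamiltonian $H_0+\sum\epsilon^jZ_j$ up to an error $O(\epsilon^\ell)$ in $L^2$. This Hamiltonian conserves the $L^2$-norm of the component of $\tilde y$ in each packet. So the vector formed by these norms changes on $[0,T]$ by at most $C\epsilon^{\ell-r}$ in $l^2$.

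On the packets in $P_1$ the weight $(1+|\lambda|)^{s/2}$ is at most $CN^{s/2}=C\epsilon^{-\ell/2}$, and on each packet it is constant up to a factor $1+o(1)$. Since $\ell/2-r\ge1$, the first assertion follows. The second follows because a fixed eigenvalue forms a packet by itself when $\epsilon$ is small.
\end{proof}

Let $\Pi_\Theta$ be the projection to the Fourier modes with $|k|\ge\Theta$. Put $N_1=N^{1/4}$ and $N_0=N^c$. By the choice of $\ell$,
\begin{equation}\label{N0}
N_0^{-s/2}\le\epsilon^{r+1}.
\end{equation}

\begin{lemma}\label{l-high}
On $[0,T]$ we have $\|\Pi_{N_1}u(t)\|_s\le C_2M+o(1)$, where $C_2$ depends only on $s$.
\end{lemma}

\begin{proof}
{\it Step 1. Reduction to a linear equation.} Write \eqref{eq} as $iu_t=-\Delta u+\cF(x,u)$. Split $u=u^\flat+u^\sharp$, where $u^\sharp=\Pi_{N_0}u$. Then
\[
\cF(x,u)=\cF(x,u^\flat)+a\,u^\sharp+b\,\overline{u^\sharp}+g_1,\qquad a=\partial_u\cF(x,u^\flat),\quad b=\partial_{\bar u}\cF(x,u^\flat),
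\]
and the function $a$ is real. By the tame product estimates and \eqref{boot},
\[
\|g_1\|_s\le C\|u^\sharp\|_{L^\infty}\le CN_0^{d-s},\qquad\|\cF(x,u^\flat)\|_{2s}+\|a\|_{2s}+\|b\|_{2s}\le CN_0^s .
\]
Let $a',b'$ be the parts of $a,b$ with frequencies less than $N_0^2$. Then the functions $a-a'$, $b-b'$ and $\Pi_{N_1/4}\cF(x,u^\flat)$ are $O(N_0^{-s})$ in $H^s$.

Let $f=\Pi_{N_1/4}u$, and let $Y$ be the vector of Fourier coefficients of the pair $(f,\bar f)$. It is indexed by $(k,\pm)$ with $|k|\ge N_1/4$, and satisfies
\begin{equation}\label{lin}
iY_t=(\mathsf D+\mathsf M(t))Y+g+g',\qquad\mathsf D=\operatorname{diag}(\pm|k|^2).
\end{equation}
Here $\mathsf M$ is the compression of the multiplication by $\big(\begin{smallmatrix}a'&b'\\-\bar b'&-a'\end{smallmatrix}\big)$, and $\|g\|_s\le CN_0^{-s/2}$. The term $g'$ comes from $u^\sharp-f$. It is bounded in $H^s$ and has frequencies $|k|\le N_1/4+N_0^2$. With $\mathsf J=\operatorname{diag}(\pm1)$, the matrix $\mathsf J\mathsf M$ is self-adjoint.

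\smallskip
{\it Step 2. Removal of non-resonant entries.} For matrices with $2\times2$ blocks $\mathsf M_{k'k}$ define
\[
\tn{\mathsf M}=\sum_{l\in\cZ}e^{|l|/N_0^2}\sup_k|\mathsf M_{k+l,k}|,\qquad\tn{\mathsf M}_j=\max_{i\le j}\ \sup_{0\le t\le T}\tn{\partial_t^i\mathsf M},
\]
where $|\cdot|$ is the sum of the moduli of the entries. This is an algebra norm. For $|k|\ge N_1/4$ we have $|k+l|^s\le|k|^se^{|l|/(2N_0^2)}$. So the operator norm of $\mathsf M$ in $H^s$ is at most $C\tn{\mathsf M}$, and the entries with $|l|\ge N_0^3/2$ contribute to it at most $Ce^{-N_0/4}\tn{\mathsf M}$.

Let $J=\lfloor s/4\rfloor$. By \eqref{eq} and \eqref{boot}, the derivatives $\partial_t^iu$, $i\le J$, are bounded in $H^{s/2}$. So are those of $a$ and $b$. Hence the matrix in \eqref{lin} satisfies $\tn{\mathsf M}_J\le C$.

Call an entry {\it resonant} if the two corresponding eigenvalues of $\mathsf D$ differ by less than $N_0^3/2$. Such an entry connects indices of the same sign. Suppose that the operator in \eqref{lin} has been brought to the form $\mathsf D+\mathsf Z_j+\mathsf M_j$, where $\mathsf Z_j$ has only resonant entries, $\mathsf J\mathsf Z_j$ and $\mathsf J\mathsf M_j$ are self-adjoint, and
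\[
\tn{\mathsf Z_j}_{J-j}\le C,\qquad\tn{\mathsf M_j}_{J-j}\le CN_0^{-3j}.
\]
This holds for $j=0$ with $\mathsf Z_0=0$. Let $\mathsf M_j^o$ be the non-resonant part of $\mathsf M_j$, and solve $[\mathsf D,\mathsf S]=-\mathsf M^o_j$ entry by entry. Then $\tn{\mathsf S}_{J-j}\le CN_0^{-3j-3}$, and $\mathsf J\mathsf S$ is skew-adjoint. The substitution $Y\mapsto e^{\mathsf S}Y$ replaces the operator by
\[
e^{-\mathsf S}(\mathsf D+\mathsf Z_j+\mathsf M_j)e^{\mathsf S}-ie^{-\mathsf S}\partial_te^{\mathsf S}.
\]
This has the same form with $j+1$ in place of $j$, and with $\mathsf Z_{j+1}=\mathsf Z_j+\mathsf M_j-\mathsf M_j^o$.

After $J$ steps we get $Y=\mathsf U(t)Y'$, where $\tn{\mathsf U^{\pm1}-1}\le CN_0^{-3}$ and
\[
iY'_t=(\mathsf D+\mathsf Z_J+\mathsf M_J)Y'+\mathsf U^{-1}(g+g'),\qquad\tn{\mathsf M_J}\le CN_0^{-s/2}.
\]
The matrix $\mathsf Z_J$ commutes with $\mathsf J$, so it is self-adjoint.

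\smallskip
{\it Step 3. An almost conserved norm.} Join $k$ and $k'$ if $|k-k'|+||k|^2-|k'|^2|\le N_0^3$, and call the connected components {\it clusters}. By Lemma~\ref{l-chain} their diameters are at most $N_0^{3(C_d+1)}=N^{1/5}$. Define $\mathsf W(k)$ as the maximum of $|k'|^s$ over the cluster of $k$ if this cluster meets $\{|k'|\ge N_1\}$, and as zero otherwise. Then $\mathsf W(k)\le2|k|^s$ for all $k$. Moreover, $\mathsf W(k)\ge|k|^s$ for $|k|\ge N_1$, and $\mathsf W(k)=0$ for $|k|\le N_1/2$.

The multiplier $\mathsf W$ commutes with $\mathsf D$ and with the self-adjoint part of $\mathsf Z_J$ formed by the entries inside clusters. The other entries of $\mathsf Z_J$ have $|l|\ge N_0^3/2$. So do all entries of $\mathsf U^{-1}$ which connect the frequencies of $g'$ with the support of $\mathsf W$. Therefore
\[
\|\mathsf WY'(t)\|\le\|\mathsf WY'(0)\|+CT\big(N_0^{-s/2}+e^{-N_0/4}\big).
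\]
The last term is $o(1)$ by \eqref{N0}. Since $\|Y-Y'\|_s=o(1)$, the lemma follows.
\end{proof}

Now write
\[
u=P_1u+(1-P_1)\Pi_{N_1}u+(1-P_1)(1-\Pi_{N_1})u .
\]
The norm $|\cdot|_s$ of the last term is at most $N^{-1/2}|(1-\Pi_{N_1})u|_{s+1}\le CN^{-1/4}$. So Lemmas \ref{l-low} and \ref{l-high} give $\|u(t)\|_s\le C_*(V,s)M$ for small $\epsilon$, as required.

Finally, let $s_1<s$. By the bound in $H^s$, the modes $j>j_0$ contribute at most $C(1+|\lambda_{j_0}|)^{s_1-s}$ to $|I(u(t))-I(u^0)|_{s_1}^\sim$, if $j_0$ is large. By Lemma~\ref{l-low} the other modes contribute $o(1)$. Letting first $\epsilon\to0$ and then $j_0\to\infty$, we complete the proof of Theorem~\ref{t-main}. \qed

\appendix
\section{}

Here we prove two known facts used in Section~\ref{s-av}. The first is due to Bourgain \cite{B99}, and to Berti and Maspero \cite{BM} for general lattices.

\begin{lemma}\label{l-chain}
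There is $C_d\ge1$ with the following property. If $\Theta$ is large and $k_0,\dots,k_J\in\cZ$ are distinct points such that $|k_{i+1}-k_i|+||k_{i+1}|^2-|k_i|^2|\le\Theta$ for all $i$, then $J\le\Theta^{C_d}$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the span of the differences of the points. We prove by induction on $j$ that $J\le\Theta^{C_j}$ if $\dim\mathcal L\le j$. The case $j=0$ is trivial. Let $\dim\mathcal L=j$ and $J'=\lfloor\Theta^{C_{j-1}}\rfloor+1$. We may assume that $J\ge J'$. Each $k_i$ lies in a piece of the chain of length $J'$, and by induction the differences in this piece span $\mathcal L$. So \eqref{cramer} applies with $t=J'\Theta$ and gives $|\pi_{\mathcal L}k_i|=O(t^{d+1})$. All the points have the same component orthogonal to $\mathcal L$. Hence they lie in a ball of radius $O(t^{d+1})$, and $J=O(t^{d(d+1)})$.
\end{proof}

For the second, cf.\ \cite{Kuk}.

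\begin{lemma}\label{l-simple}
For almost every $V$ the spectrum of $A_V$ is simple.
\end{lemma}

\begin{proof}
Let $\zeta,\zeta'$ be real orthonormal eigenfunctions with the same eigenvalue. The functions $\zeta\zeta'$ and $\zeta^2-\zeta'^2$ cannot both vanish identically. So for some $W=\cos m\cdot x$ or $W=\sin m\cdot x$, the compression of $W$ to the eigenspace is not scalar. Then two different analytic branches of eigenvalues of $A_{V+tW}$ meet at $t=0$, see \cite{Kato}. On each line parallel to $W$ this happens at no more than countably many points. There are countably many functions $W$, so the assertion follows from Fubini's theorem.
\end{proof}

\end{document}
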